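\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,dsfont}
\usepackage[hidelinks]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathds 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Decay due to an arbitrary conductor]{Exponential decay of the Maxwell system due to an arbitrary conductor in media with random impedance}
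\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Maxwell system in an arbitrary smooth cavity with perfectly conducting walls. We start from any smooth medium with proportional permittivity and permeability, and multiply its impedance by a H\"older continuous random factor. This does not change the light rays. We prove that, almost surely, the resulting system is exactly observable from every non-empty open set, and that every conductor, however small and wherever placed, produces uniform exponential convergence to equilibrium. No non-trapping or geometric control condition is imposed. The proof combines Morawetz estimates up to the boundary with a comparison of the random operator and its model in free probability.
\end{abstract}

\maketitle

\section{Introduction}

A conductor inside a cavity absorbs electromagnetic energy. Whether it does so at a uniform exponential rate is usually decided by geometry, since light rays that miss the conductor carry waves that are hardly damped. We show that this obstruction can be removed in every smooth cavity, for all conductors at once, by an arbitrarily small change of the material which leaves the rays as they are.

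On a bounded domain $\Omega\subseteq\R^3$ with outer normal $\nu$ we study the system
\begin{equation}\label{eq:maxwell}
\begin{aligned}
\epsilon\partial_tE&=\curl H-\sigma E,\qquad \mu\partial_tH=-\curl E&&\text{in }\Omega,\\
E\times\nu&=0&&\text{on }\partial\Omega,
\end{aligned}
\end{equation}
with permittivity $\epsilon$, permeability $\mu$ and a conductivity $\sigma\ge0$ which is positive on a set $\omega$.

For constant $\epsilon$ and $\mu$, Phung \cite{Ph} proved exponential decay under the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}. Nicaise and Pignotti \cite{NP} established observability from a collar at $\partial\Omega$ for scalar coefficients. Our starting point is the work of Nutt and Schnaubelt \cite{NS}. They obtain observability and exponential decay for matrix-valued $C^1$-coefficients under two geometric hypotheses: $\omega$ contains a collar, and $\epsilon,\mu$ satisfy a radial non-trapping condition. Without geometric hypotheses, strong and semi-uniform stability are known, see \cite{Wa} and the references there.

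For smooth isotropic media some geometric hypothesis is necessary, because of Gaussian beams, cf.\ \cite{Ra}. In a ball filled with vacuum, for instance, no conductor at positive distance from the wall gives uniform decay. For scalar waves, geometric control remains sufficient for $C^1$-metrics \cite{BDL}, whereas H\"older coefficients can destroy observability \cite{CZ}. On Anosov surfaces every non-trivial smooth damping gives exponential decay, but with a loss of derivatives \cite{DJN}.

\smallskip

We take any smooth $\Omega$ and any smooth, pointwise proportional matrices $\epsilon_0,\mu_0$. This includes all smooth isotropic media, with arbitrary trapping. We set
\begin{equation}\label{eq:medium}
\epsilon=e^{-2q}\epsilon_0,\qquad \mu=e^{2q}\mu_0
\end{equation}
for the Gaussian field $q$ in \eqref{def:q}, which belongs to $C^\alpha$ for all $\alpha<\frac12$. The eikonal equation does not depend on $q$. Our main results hold almost surely, once the strength of the field exceeds a threshold that does not depend on $\omega$ or $\sigma$.
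\begin{itemize}
\item Theorem~\ref{thm:obs}: the undamped charge-free system is exactly observable through the electric field on \emph{every} non-empty open set.
\item Theorem~\ref{thm:decay}: for \emph{every} conductor as in \eqref{eq:conductor}, all $L^2$-solutions converge to equilibrium at a uniform exponential rate.
\end{itemize}
By Corollary~\ref{cor:dense}, such media exist arbitrarily close to $(\epsilon_0,\mu_0)$ in $C^\alpha$. For them both geometric hypotheses of \cite{NS} can be dropped. We do not treat non-proportional $\epsilon_0,\mu_0$, and our decay rate is not explicit.

\smallskip

The regularity $\frac12$ is chosen so that waves of all high frequencies are scattered at the same rate. This is the scaling of radiative transfer \cite{RPK,EY}. Kinetic limits describe data that are independent of the medium. Observability, however, concerns all data, including those adapted to the realization. We therefore work in operator norm and use the intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel \cite{BBH}. Random matrix inequalities and self-consistent equations were applied to weak disorder by Black, Drogin and Hern\'andez \cite{BDH}. We also borrow Witten's deformation \cite{Wi}, the matrix Dyson equation \cite{HT}, and a Fock space factorization in the spirit of Lehner \cite{Le}.

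Section~\ref{sec:2} contains the setting and local resolvent bounds for the smooth background. In Section~\ref{sec:3} we analyze a single scattering event. The main difficulty of a general cavity is that waves may refocus at the scatterer, so that the Dyson equation has no explicit approximate solution. Proposition~\ref{prop:scat}\,c) allows us to solve it without any information on the long-time behavior of rays. In Section~\ref{sec:4} we show that absorption spreads from one ball to the whole cavity in the free model, and we transfer this fact to the random medium. The last section deals with the charges and proves exponential decay.

\section{Notation, assumptions and auxiliary results}\label{sec:2}

\subsection*{Assumptions}
The following hypothesis is always in force.
\begin{enumerate}
\item[(H)] $\Omega\subseteq\R^3$ is a bounded connected open set with $C^\infty$-boundary. We have $\epsilon_0=e^{-2q_0}\kappa$ and $\mu_0=e^{2q_0}\kappa$, where $q_0\in C^\infty(\ol\Omega,\R)$ and $\kappa\in C^\infty(\ol\Omega,\R^{3\times3}_{\rm sym})$ is positive definite.
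\end{enumerate}
We call $\sigma\in L^\infty(\Omega,\R^{3\times3}_{\rm sym})$ a \emph{conductor} if there is a non-empty open Lipschitz set $\omega\subseteq\Omega$ such that
\begin{equation}\label{eq:conductor}
\sigma\ge\sigma_0>0\text{ on }\omega,\qquad\sigma=0\text{ on }\Omega\setminus\omega,\qquad\partial\omega\cap\Omega\text{ is compact}.
\end{equation}
Both small interior balls and collars are allowed.

Distances, volumes and balls $B(y,r)\subseteq\ol\Omega$ refer to the metric $g=(\det\kappa)\kappa^{-1}$. The Fourier transform is unitary, and $\Im B=(B-B^*)/2i$ for operators.

\subsection*{The random impedance}
Fix a real radial $\varphi\in C_c^\infty(\{|x|<1\})$ normalized by $\int_0^\infty t^3|\hat\varphi(te_1)|^2\dd t=\pi^{-2}$. Put $\varphi_{\rho,y}(x)=\varphi(g(y)^{1/2}(x-y)/\rho)$ for $y\in\Omega$ and $0<\rho<c_0\dist(y,\partial\Omega)$. Here $c_0$ is so small that $\varphi_{\rho,y}$ is supported in $B(y,2\rho)\Subset\Omega$. Let $\mathcal W$ be real white noise on this parameter set with respect to $\mathrm dm=\rho^{-4}\dd\rho\dd\mathrm{vol}(y)$. For a strength $\gamma\ge1$ we define
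\begin{equation}\label{def:q}
q=\gamma^{1/2}\int\rho^{1/2}\varphi_{\rho,y}\dd\mathcal W(\rho,y).
\end{equation}
The part $q^{(j)}$ with $2^{-j-1}<\rho\le2^{-j}$ satisfies $\mathbb E|\nabla^lq^{(j)}(x)|^2\lesssim2^{(2l-1)j}$. Gaussian moment bounds, Sobolev's embedding and the Borel--Cantelli lemma give $\|\nabla^lq^{(j)}\|_\infty\lesssim2^{(l-\alpha)j}$ almost surely, for $l=0,1$ and all $\alpha<\frac12$. Hence $\sum_jq^{(j)}$ converges in these spaces $C^\alpha(\ol\Omega)$.

For a large frequency $\lambda$, let $\rho_\lambda\in(\frac12\lambda^{-3},\lambda^{-3}]$ be a power of $2$, and let $q_\lambda$ be the part of \eqref{def:q} with $\rho>\rho_\lambda$. It is smooth, and almost surely
\begin{equation}\label{eq:trunc}
\|q-q_\lambda\|_\infty\lesssim\lambda^{-6/5},\qquad\|\nabla q_\lambda\|_\infty\lesssim\lambda^{9/5}.
\end{equation}

\subsection*{Generation results}
Let $\epsilon,\mu$ be given by \eqref{eq:medium} and let $X_e=L^2_\epsilon(\Omega)\times L^2_\mu(\Omega)$ be the energy space. We write $H_{t0}(\curl)$ for the fields in $H(\curl)$ with zero tangential trace, and $\mathcal N$ for its subspace of curl-free fields. The operator
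\[A(E,H)=\big(\epsilon^{-1}(\curl H-\sigma E),-\mu^{-1}\curl E\big),\qquad\dom A=H_{t0}(\curl)\times H(\curl),\]
generates a contraction semigroup $T(\cdot)$ on $X_e$. For $\sigma=0$ we obtain a skew-adjoint operator $A_0$. It has compact resolvent on the space $X_0=(\ker A_0)^\perp$ of charge-free fields. Both curl operators have closed range, and $\nabla H^1_0(\Omega)$ has finite codimension in $\mathcal N$. These standard facts need no smoothness of $\epsilon$ and $\mu$, see \cite{NS,Wa}.

\subsection*{The Hodge--Dirac operator}
Let $\cH$ be the space of complex $L^2$-forms of all degrees on $(\Omega,g)$. On $\{u\in H^1\mid\nu\wedge u=0\text{ on }\partial\Omega\}$ we consider the self-adjoint operator $D=d+d^*$ and the skew-adjoint operator $Q=d-d^*$. They anticommute, and we have $\|Qu\|=\|Du\|$ and $\|u\|_{H^1}\lesssim\|Du\|+\|u\|$, see \cite[Chapter~5]{Ta}. For real smooth $p$ we set
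\[V_p=[Q,p]=dp\wedge{}+\iota_{\nabla p}.\]
This is a symmetric multiplication operator.

Suppose for the moment that $q$ is smooth, and let $p=q_0+q$. We regard $E$ as a one-form and $\mu H$ as a two-form. Then
\begin{equation}\label{eq:forms}
(E,H)\mapsto e^{-p}(E+i\mu H)
\end{equation}
maps $X_e$ into $\cH$ and preserves the energy density. On $X_0$ it intertwines $iA_0$ with $d_p+d_p^*=D+V_p$, where $d_p=e^{-p}de^p$.

The Euclidean operator $D_0$ has the symbol $c(\xi)=i(\xi\wedge{}-\iota_\xi)$. For $\theta\in S^2$ let $\pi_\pm(\theta)=\frac12(1\pm c(\theta))$. The matrix $v(k)=k\wedge{}+\iota_k$ satisfies
\begin{equation}\label{eq:clifford}
\begin{gathered}
v(k)^2=|k|^2,\qquad v(k)c(\xi)=-c(\xi)v(k),\\
\pi_+(\theta)\pi_-(\theta')\pi_+(\theta)=\tfrac14|\theta-\theta'|^2\pi_+(\theta).
\end{gathered}
\end{equation}
In particular, $DV_p+V_pD$ has order zero and is bounded pointwise by $C(|\nabla^2p|+|\nabla p|)$.

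A chart \emph{adapted} at $y$ is a chart of fixed size with $g(y)=I$, together with an orthonormal frame which equals the coordinate frame at $y$. Near $\partial\Omega$ we take boundary normal coordinates $(x',x_3)$ and a frame containing $\partial_3$. We then extend $g$ evenly to $x_3<0$, the tangential components of forms oddly, and the normal ones evenly. The extended metric is Lipschitz, and $\dom D$ is mapped into $H^1$. The operator $D$ becomes a system with Lipschitz principal coefficients and bounded lower order terms, so that
\begin{equation}\label{eq:freeze}
|Du-D_0u|\lesssim|x-y|\,|\nabla u|+|u|.
\end{equation}

\subsection*{Local resolvent bounds}
For large $\lambda$ and $1\le\eta\le\lambda$ we write
\begin{gather*}
h=\lambda^{-1},\qquad P=D-\lambda,\qquad\la P\ra=1+|P|,\qquad G_\eta=(P-i\eta)^{-1},\\
\Pi_\eta=\1_{[-\eta,\eta]}(P),\qquad\Pi=\Pi_{\lambda^{1/4}}.
\end{gather*}
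Until the end of Section~\ref{sec:3}, constants do not depend on $\lambda$, $\eta$, $\gamma$ or the balls involved. The first estimate follows the method of \cite{PV}.

\begin{Lemma}\label{lem:mor}
Let $B,B'$ be balls with radii $r,r'$.
\begin{enumerate}
\item[a)] If $r,r'\ge h$, then $\|\1_BG_\eta\1_{B'}\|\lesssim\sqrt{rr'}$.
\item[b)] For all $r>0$ we have $\|\1_BG_\eta\1_B\|\lesssim r$ and $\|G_\eta\1_B\|^2\lesssim r/\eta$. If $r\lesssim h$, then $\|\1_BQG_\eta\1_B\|\lesssim1$.
\item[c)] We have $\|\Pi_\eta\1_B\|^2\lesssim\eta r$ and $\|\la P\ra^{-1/2}\1_B\|^2\lesssim r\log\lambda$. Multiplication operators $F$ satisfy $\|\Pi_\eta F\|_{\HS}^2\lesssim\eta\lambda^2\|F\|_{L^2}^2$.
\end{enumerate}
Parts a) and b) also hold for $G_\eta^*$ and $(D+\lambda+i\eta)^{-1}$.
\end{Lemma}

\begin{proof}
1) Let $k=\lambda+i\eta$, $u=(D^2-k^2)^{-1}f$, $e=|\nabla u|+\lambda|u|$ and $N=\int|f|e$. Then $|G_\eta f|=|(D+k)u|\lesssim e$. The imaginary and real parts of $\la f,u\ra$ give $\eta\|e\|^2\lesssim N$.

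We use a chart adapted at the center of $B$, which we take as origin. On $\partial\Omega$ the tangential components of $u$ vanish, and the normal ones satisfy a Robin condition $\partial_3u_n=S(x')u_n$. We multiply the latter by $e^{-x_3S}$, reflect, and cut off. This yields a compactly supported $w\in H^2$ with
\[-\partial_i(g^{ij}\partial_jw)-\lambda^2w=F,\qquad|F|\lesssim|f|+\eta e.\]
Let $r\ge h$ and $a=(r^2+|x|^2)^{1/2}$. We test with the Morawetz multiplier $\nabla a\cdot\nabla w+\frac12(\Delta a)w$, which is $O(e)$. Since $g$ is Lipschitz, $|g-I|\lesssim|x|$ and $|\nabla^ja|\lesssim a^{1-j}$, the terms containing $g-I$ are $O(\|e\|^2)$ after one integration by parts. Thus
\[\int\nabla^2a(\nabla w,\nabla\ol w)-\frac14\int(\Delta^2a)|w|^2\lesssim N.\]
Here $\nabla^2a\ge r^2a^{-3}$ and $-\Delta^2a=15r^4a^{-7}$. It follows that
\[\int_{|x|<4r}\big(|\nabla w|^2+r^{-2}|w|^2\big)\lesssim rN.\]
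Testing with $\chi(x/r)w$ for a cutoff $\chi$, we also control $\lambda^2|w|^2$ on $\{|x|<2r\}$. Hence $\int_Be^2\lesssim rN$. For radii exceeding the size of the chart this is clear anyway. If $f$ is supported in $B'$, the same estimate on $B'$ gives $N\lesssim r'\|f\|^2$, and a) follows.

2) Let $r\lesssim h$ and let $f$ be supported in $B$. For a cutoff $\chi$ at scale $h$, part a) and ellipticity imply
\begin{equation}\label{eq:H1}
\|\chi G_\eta f\|_{H^1}\lesssim\|f\|.
\end{equation}
Sobolev's embedding gives $\|u\|_{L^2(B)}\lesssim r\|u\|_{H^1}$. Together with $\eta G_\eta^*G_\eta=\Im G_\eta$, this proves b). The last assertion of the lemma follows by complex conjugation and by conjugation with $(-1)^{\deg}$.

3) The first two bounds in c) follow from $\Pi_\eta\le2\eta\Im G_\eta$ and
\begin{equation}\label{eq:dyadic}
\la P\ra^{-1}\lesssim\sum_{1\le2^j\le\lambda}\Im G_{2^j}+(\lambda+|D|)^{-1}.
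\end{equation}
For $u\in\ran\Pi_\eta$, elliptic regularity at scale $h$ yields
\[|u(x)|^2\lesssim\lambda^3\big(\|u\|^2_{L^2(B(x,h))}+\|h^2D^2u\|^2_{L^2(B(x,h))}\big)\lesssim\eta\lambda^2\|u\|^2.\]
This bounds the kernel of $\Pi_\eta$ on the diagonal and gives the third estimate.
\end{proof}

We call $y$ an \emph{interior point} if $\dist(y,\partial\Omega)\ge\lambda^{-7/8}$. The next lemma shows in particular that the remaining points are negligible, even for whispering gallery modes.

\begin{Lemma}\label{lem:flat}
a) For $u\in\dom D$ and $\Gamma=\{\dist(\cdot,\partial\Omega)<4\lambda^{-7/8}\}$ we have
\[\|u\|^2_{L^2(\Gamma)}\lesssim\lambda^{-1/8}\big(\|u\|^2+h\|Pu\|^2\big).\]
b) For real $p\in C_c^\infty(\Omega)$ and $n=\|\nabla p\|_{L^2}+\lambda^{1/2}\|p\|_{L^2}$ we have
\[\|\Pi V_p\Pi\|_{\HS}^2\lesssim\lambda^{-1/4}\big(\lambda^3n\|p\|_{L^2}+\lambda^{3/2}n^2\big).\]
\end{Lemma}

\begin{proof}
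Let $r=\lambda^{-1/2}$. Take a partition $\sum\chi_j^2=1$ with $|\nabla\chi_j|\lesssim1/r$, subordinate to boundedly overlapping balls $B_j$ of radius $r$. Let $M$ be the Fourier multiplier $M(\xi)=(1+r||\xi|-\lambda|)^{-1}$. Since $r^2\lambda=1$, inequality \eqref{eq:freeze} implies, in adapted charts,
\begin{equation}\label{eq:loc}
\|M^{-1}\chi_ju\|\lesssim\|u\|_{L^2(B_j)}+r\|Pu\|_{L^2(B_j)}.
\end{equation}
We have $\sup_{\xi'}\int M^2\dd\xi_3\lesssim\lambda^{3/4}$. Hence the squared $L^2$-norm of $\chi_ju$ on any plane $\{x_3=\text{const}\}$ is $\lesssim\lambda^{3/4}\|M^{-1}\chi_ju\|^2$. Integrating in $x_3$ and summing over $j$, we obtain a).

Put $J_j=M^{-1}\chi_j\Pi$. By \eqref{eq:loc} and Lemma~\ref{lem:mor}\,c), we have $\sum J_j^*J_j\lesssim1$ and $\|J_j\|^2\lesssim\lambda^{1/4}r=\lambda^{-1/4}$. We can write $\Pi V_p\Pi=\sum J_j^*MF_jMJ_j$. The entries of $F_j$ are sums of Lipschitz functions times first derivatives of $p_j=\tilde\chi_jp$, where $\tilde\chi_j$ is a slightly larger cutoff and $p_j$ is extended evenly. Therefore
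\[\|\Pi V_p\Pi\|_{\HS}^2\lesssim\lambda^{-1/4}\sum_j\int|\hat F_j(k)|^2(M^2*M^2)(k)\dd k.\]
Radial functions satisfy $|f*f(k)|\le2\pi|k|^{-1}(\int_0^\infty|f(s)|s\dd s)^2$. We apply this to the part of $M^2$ on $\{|\xi|\le2\lambda\}$ and use $M^2\lesssim(r|\xi|)^{-2}$ elsewhere. The result is $M^2*M^2\lesssim\lambda^3|k|^{-1}+\lambda^{3/2}$. Since $\|F_j\|_{L^2}\lesssim\|\nabla p_j\|_{L^2}$ and $\|F_j\|_{\dot H^{-1}}\lesssim\|p_j\|_{L^2}$, assertion b) follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection*{Gaussian matrices}
Let $X=\sum g_jA_j$, with self-adjoint $N\times N$ matrices $A_j$ and independent standard Gaussians $g_j$. Let $\ell_j$ be the creation operators on the full Fock space, so that $\ell_i^*\ell_j=\delta_{ij}$. One sets
\[X_{\rm free}=\sum A_j\otimes(\ell_j+\ell_j^*),\quad s(X)^2=\Big\|\sum A_j^2\Big\|,\quad v(X)=\sup_{\sum b_j^2\le1}\Big\|\sum b_jA_j\Big\|_{\HS}.\]
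The spectrum of the free model and both parameters depend only on the covariance, so that countable sums are allowed. We have $\|X_{\rm free}\|\le2s(X)$, and by \cite{Tr},
\begin{equation}\label{eq:tropp}
\mathbb P(\|X\|\ge t)\le2Ne^{-t^2/2s(X)^2}.
\end{equation}
The next result is Theorem~2.1 in the arXiv version of \cite{BBH}, where we have bounded its parameter $\sigma_*$ by $v$.

\begin{Theorem}\label{thm:BBH}
There is a universal $C$ such that for every self-adjoint matrix $B$ and $t\ge0$, with probability at least $1-e^{-t^2}$, the spectrum of $B+X$ lies within distance
\[C\big(v(X)^{1/2}s(X)^{1/2}(\log N)^{3/4}+v(X)t\big)\]
of the spectrum of $B\otimes1+X_{\rm free}$.
\end{Theorem}

\section{Scattering estimates}\label{sec:3}

We put $G=G_\gamma$. A sequence of parameters $(\gamma,r,\lambda)$ is called \emph{admissible} if
\[\gamma\to\infty\qquad\text{and}\qquad\lambda^{-1/10}\le r\le1/\gamma.\]
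In this section limits are taken along admissible sequences. Points and functions may depend on the index, which is suppressed, and we pass to subsequences freely. An inequality that eventually holds along every such sequence holds uniformly for all sufficiently large $\gamma$.

\subsection*{Point sources}
Let $y$ be an interior point. We use a chart adapted at a point at distance $o(1)$ from $y$, and set $f_y(x)=h^{-3/2}f((x-y)/h)$ for compactly supported $f\in L^2(\R^3)$. We write
\[R_0=(D_0-1-i0)^{-1},\qquad\cF f=\sqrt\pi\,\pi_+\hat f|_{S^2},\]
so that $\Im\la R_0f,f\ra=\|\cF f\|^2_{L^2(S^2)}$. The next lemma is a version with boundary of the high-frequency limits in \cite{BCKP,Ca}. The use of tangential motion to exclude quick returns goes back to Ivrii \cite{Iv}.

\begin{Lemma}\label{lem:source}
Let $f,f'$ be bounded in $L^2$ and supported in a fixed ball.

a) We have $\lambda\la Gf_y,f'_y\ra-\la R_0f,f'\ra\to0$.

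b) Let $f\rightharpoonup f_\infty$ and $u=(\lambda/r)^{1/2}Gf_y$. Reflect $u$ and dilate it unitarily by $1/r$, so that $y\to y_\infty$. Its scalar semiclassical measure $\mathfrak m$, for the parameter $h/r$, lives on $\R^3\times S^2$ and satisfies
\begin{equation}\label{eq:rays}
\int a\dd\mathfrak m\ge2\int_{S^2}\int_0^\infty e^{-2t}a(y_\infty+t\theta,\theta)\,|\cF f_\infty(\theta)|^2\dd t\dd\theta,\qquad a\ge0.
\end{equation}
If $r=1/\gamma$, no mass is lost in the limit. In this case $\mathfrak m$ equals the measure on the right, plus its mirror image if the boundary stays at finite distance. The same holds for $G^*$ with $y_\infty-t\theta$ in place of $y_\infty+t\theta$.
\end{Lemma}

\begin{proof}
1) By \eqref{eq:H1}, the rescaled localized resolvents and their adjoints are bounded from $L^2$ to $H^1$. It is thus enough to prove a) for fixed $f,f'\in C_c^\infty$.

First let $f=\partial_1f^1$ with $f^1\in C_c^\infty$. Let $\psi$ be the coordinate $x_1-y_1$, cut off at a fixed scale in such a way that $\partial_\nu\psi=0$. Both $C=[D,\psi]$ and the Lie derivative $Y$ along $\nabla\psi$ preserve the boundary condition. We have $DC+CD=-2Y+O(1)$, and $[D,Y]$ has order one. With $k=\lambda+i\eta$ we compute
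\begin{align*}
G_\eta(DC+CD)G_\eta&=CG_\eta+G_\eta C+2k[\psi,G_\eta],\\
G_\eta^2Y&=G_\eta YG_\eta-G_\eta^2[D,Y]G_\eta.
\end{align*}
On the supports of $f^1_y$ and $f'_y$ we have $|\psi|\lesssim h$. Lemma~\ref{lem:mor} gives $\|G_\eta f_y^1\|^2+\|G_\eta^*f'_y\|^2\lesssim h/\eta$, and hence $\|G_\eta f^1_y\|^2_{H^1}\lesssim\lambda/\eta$. We infer
\[|\la G_\eta^2Yf^1_y,f'_y\ra|\lesssim h+\eta^{-2}.\]
We integrate $\partial_\eta G_\eta=iG_\eta^2$ from $\gamma$ to $\delta\lambda$ and use $hYf^1_y=f_y+o(1)$. It follows that
\[\lambda\la(G-G_{\delta\lambda})f_y,f'_y\ra=O(\delta+\gamma^{-1})+o(1).\]
For fixed $\delta$ the rescaled functions $\lambda G_{\delta\lambda}f_y$ are bounded in $L^2$. Since $\lambda\dist(y,\partial\Omega)\to\infty$, they converge weakly to $(D_0-1-i\delta)^{-1}f$. Letting $\delta\to0$ proves a) for $f=\partial_1f^1$, and likewise for $f=\partial_2f^2$.

For general $f$, take $\chi\in C_c^\infty(\R^2)$ with integral one, and put $f^R(x)=R^{-2}\chi(x'/R)\int f(z',x_3)\dd z'$. Then $f-f^R$ has the form $\partial_1f^1+\partial_2f^2$. The term $f^R$ contributes $O(R^{-1/2})$, by Lemma~\ref{lem:mor}\,a) and its Euclidean analogue \cite{AH}. So a) is shown. We note the consequences
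\begin{equation}\label{eq:mass}
\lambda\gamma\|Gf_y\|^2-\|\cF f\|^2\to0,\qquad\lambda\gamma\|(1-\Pi)Gf_y\|^2\lesssim\gamma\lambda^{-1/4}\to0,
\end{equation}
where the second one uses $|(1-\Pi)G|\lesssim|G_{\lambda^{1/4}}|$. They also hold for $G^*$.

2) We use standard facts on semiclassical measures \cite[Chapter~5]{Zw}. After dilation $u$ is bounded in $L^2_{\rm loc}$ by Lemma~\ref{lem:mor}. It solves
\[r(P-i\gamma)u=F:=(\lambda r)^{1/2}f_y,\]
plus the mirror image of the source. By \eqref{eq:freeze}, $(hD_0-1)u\to0$ locally. So the matrix-valued measure lives on $\{|\xi|=1\}$ and is polarized along $\pi_+$.

We pair the equation with $\mathrm{Op}(a)u$ for real $a\in C_c^\infty(\R^6)$ and take imaginary parts. The dilated principal coefficients have Lipschitz constant $O(r)$ and the lower order terms are $O(r)$. Hence only $D_0$ contributes to the limit of the commutator.

To compute the source term we zoom in at $y$ to scale $h$. There $\lambda Gf_y\to R_0f_\infty$ in $L^2_{\rm loc}$ by a), and the mass of $\lambda Gf_y$ in balls of radius $R\ge1$ is $O(R)$. Moreover, $\mathrm{Op}(a)f$ converges to $a(y_\infty,-i\nabla)f_\infty$ in all polynomially weighted $L^2$-spaces. With $\tau=\lim r\gamma\in[0,1]$ we arrive at
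\[\theta\cdot\nabla_x\mathfrak m+2\tau\mathfrak m=2\delta_{y_\infty}\otimes|\cF f_\infty|^2\dd\theta,\]
plus the mirror image of the right side. Since $\mathfrak m\ge0$, integration along lines gives \eqref{eq:rays}. If $r=1/\gamma$, the resulting lower bound already accounts for the total mass in \eqref{eq:mass}. The argument for $G^*$ only differs by signs.
\end{proof}

\subsection*{The covariance operator}
We abbreviate $V_{\rho,y}=V_{\varphi_{\rho,y}}$. For bounded $B$ we set
\[\cS[B]=\int_{\rho>\rho_\lambda}\rho\,V_{\rho,y}BV_{\rho,y}\dd m,\qquad\text{so that}\qquad\mathbb E\,V_{q_\lambda}BV_{q_\lambda}=\gamma\cS[B].\]
This map preserves positivity. Let $\cS_K$ be its part with $h/K\le\rho\le Kh$. Since $|V_{\rho,y}|\lesssim1/\rho$, Lemma~\ref{lem:mor} yields
\begin{equation}\label{eq:Slog}
\|\cS[G_\eta]\|\lesssim\log\lambda,\qquad\|\cS[\la P\ra^{-1}]\|\lesssim\log^2\lambda.
\end{equation}
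Near the frequency $\lambda$ only the scales $\rho\sim h$ matter. It is here that we need the perturbation to affect the impedance only.

\begin{Lemma}\label{lem:tails}
Let $K\ge1$, and let $\cS'$ be a part of $\cS$ containing only scales $\rho\notin(h/K,Kh)$. Then $\|\Pi_{\lambda/2}\cS'[G_\eta]\Pi_{\lambda/2}\|\lesssim1/K$.
\end{Lemma}

\begin{proof}
Let $u,w\in\ran\Pi_{\lambda/2}$, $k=\lambda+i\eta$, $\phi=\varphi_{\rho,y}$ and $V=V_\phi$. We write $|\cdot|_B$ for the $L^2$-norm on $B(y,2\rho)$.

1) Let $\rho\ge h$. We set $u'=(D+k)^{-1}u$, $w'=(D+\bar k)^{-1}w$ and $V'=DV+VD=O(\rho^{-2})$. The identity $G_\eta V(D+k)=G_\eta V'-V$ and its analogue for $G_\eta^*$ give
\[\la G_\eta Vu,Vw\ra=\la G_\eta V'u',V'w'\ra-\la V'u',Vw'\ra-\la Vu',Vw\ra.\]
By Lemma~\ref{lem:mor}, we thus have
\[\rho|\la G_\eta Vu,Vw\ra|\lesssim(\lambda\rho)^{-1}|\lambda u'|_B\big(|\lambda w'|_B+|w|_B\big).\]

2) Let $\rho\le h$. We insert $V=Q\phi-\phi Q$ and use
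\begin{gather*}
Q^*G_\eta Q=-(D-k)-k^2(D+k)^{-1},\qquad G_\eta Q=-Q(D+k)^{-1},\\
2\la D\phi u,\phi w\ra=\la\phi^2Du,w\ra+\la\phi^2u,Dw\ra.
\end{gather*}
Lemma~\ref{lem:mor}\,b) then implies
\[\rho|\la G_\eta Vu,Vw\ra|\lesssim\lambda\rho\,\big(|u|_B+|hDu|_B+|hQu|_B\big)\big(|w|_B+|hDw|_B+|hQw|_B\big).\]
All functions in these local norms have global norm $\lesssim\|u\|$ or $\lesssim\|w\|$. It remains to integrate with respect to $\rho^{-3}\dd\mathrm{vol}(y)\dd\rho/\rho$.
\end{proof}

The following three facts are all that we need to know about the scattering process.

\begin{Proposition}\label{prop:scat}
There are constants $c_1,C_1>0$ and $\zeta\in\mathbb C$ with $\Im\zeta=1$ such that the following holds along every admissible sequence.
\begin{enumerate}
\item[a)] $\|\Pi(\cS[G]-\zeta)\Pi\|\to0$.
\item[b)] Let $x_0,x_1\in\ol\Omega$ have distance at most $2r$. Let $u\in\dom D$ be supported in $B(x_1,r/2)$ with $\|Pu\|\le\lambda^{1/2}\|u\|$. Then eventually
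\[\la\cS_2[G^*\1_{B(x_0,r)}G]u,u\ra\ge c_1r\|u\|^2,\]
and the same is true with $G$ and $G^*$ exchanged.
\item[c)] The linear map $\Psi(B)=\gamma\Pi\cS[GBG]\Pi$ on the bounded operators satisfies $\|\Psi\|\le C_1$ and $\|\Psi\circ\Psi\|\to0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
1) \emph{Freezing the coefficients.} For fixed $K$ we have
\begin{equation}\label{eq:SK}
\la\cS_K[B]u,w\ra=\int_{1/K}^K\int\lambda\la B\,hV_{ht,y}u,hV_{ht,y}w\ra\frac{\mathrm{dvol}(y)}{h^3}\frac{\mathrm dt}{t^3}.
\end{equation}
So $\cS_K[B]$ depends only on the \emph{local forms} $\lambda\la Bf_y,f'_y\ra$ for $f,f'$ supported in a fixed ball. Suppose that $\lambda B$, localized to balls of radius $2Kh$, is uniformly bounded. Then $\cS_K[B]$ is bounded, and its commutator with a function $\chi$ has norm $O(h\|\nabla\chi\|_\infty)$.

Let $\|u\|=1$ and $\|Pu\|\le\lambda^{1/2}$. We use the partition from Lemma~\ref{lem:flat} and remove the boundary layer by part a) of that lemma. Up to an error $o(1)$, the form $\la\cS_K[B]u,u\ra$ then becomes a sum over pieces $u_j$. Each piece is supported in a ball of radius $\lambda^{-1/2}$, at distance at least $2\lambda^{-7/8}$ from $\partial\Omega$, and
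\[\sum\|u_j\|^2\to1,\qquad\sum\|(hD_0-1)u_j\|^2\to0.\]
Suppose now that the local forms at interior points converge uniformly to the form of a Fourier multiplier $b$. On each piece we can then replace \eqref{eq:SK} by its translation invariant version. This is the multiplier $s_K(-ih\nabla)$ with
\[s_K(\xi)=\int C_K(k)\,v(k)b(\xi+k)v(k)\dd k,\qquad C_K(k)=\int_{1/K}^Kt^3|\hat\varphi(tk)|^2\dd t.\]
In our cases $s_K$ is bounded and Lipschitz. Therefore only $\pi_+s_K\pi_+$ on $S^2$ contributes to the limit. In the same way, a lower bound for the local forms gives a lower bound for $\la\cS_K[B]u,u\ra$.

2) \emph{Proof of a).} By Lemma~\ref{lem:source}\,a), step 1) applies to $B=G$ with $b=(c(\xi)-1-i0)^{-1}$. In view of \eqref{eq:clifford} and rotational symmetry, $s_K(\theta)$ is a combination of $1$ and $c(\theta)$ with coefficients independent of $\theta\in S^2$. Hence $\pi_+s_K\pi_+=\zeta_K\pi_+$ for a constant $\zeta_K$, and $\|\Pi(\cS_K[G]-\zeta_K)\Pi\|\to0$. Moreover,
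\begin{equation}\label{eq:rate}
\Im\zeta_K=\frac\pi4\int_{S^2}C_K(\theta'-\theta)|\theta'-\theta|^4\dd\theta'.
\end{equation}
This tends to $1$ as $K\to\infty$, because $C_K(k)$ increases to $\pi^{-2}|k|^{-4}$. Since $\Pi\ne0$ by \eqref{eq:mass}, Lemma~\ref{lem:tails} shows that $(\zeta_K)$ is a Cauchy sequence and that a) holds for its limit.

3) \emph{Proof of b).} We dilate by $1/r$. Let $U\subseteq S^2$ be the cap of radius $1/20$ around the limiting direction of $x_0-x_1$, or any such cap if the limit points coincide. Every ray from $B(x_1,2/3)$ with direction in $U$ lies in $B(x_0,0.9)$ during a time interval of length $1/10$ within $[0,3]$. The reflected function has at most twice the mass of the original one in this ball. So \eqref{eq:rays} implies
\[\lambda r^{-1}\|\1_{B(x_0,r)}Gf_y\|^2\ge c\int_U|\cF f|^2\dd\theta-o(1)\|f\|^2\]
with an absolute $c>0$. This holds uniformly for interior $y\in B(x_1,2r/3)$ and $f$ supported in a fixed ball, since Lemma~\ref{lem:source} allows arbitrary sequences.

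We apply step 1) to $B=r^{-1}G^*\1_{B(x_0,r)}G$ with $K=2$. The resulting lower bound is $c$ times the integral \eqref{eq:rate} restricted to $U$. As $\hat\varphi$ is radial and analytic, $C_2(k)>0$ for $k\ne0$. The integral is therefore bounded below, uniformly in $\theta$ and in the center of $U$. For $G^*$ one uses $-U$.

4) \emph{Reduction of c).} For any part $\cS'$ of $\cS$, the Cauchy--Schwarz inequality gives
\[\gamma|\la\cS'[GBG]u,w\ra|\le\|B\|\la\cS'[\Im G]u,u\ra^{1/2}\la\cS'[\Im G]w,w\ra^{1/2}.\]
By Lemma~\ref{lem:tails}, $\Psi$ is bounded, and it changes by $O(1/K)$ if $\cS$ is replaced by $\cS_K$. We fix $K$, let $\|B\|\le1$, and put $\mathfrak s(u,w)=\gamma\la\cS_K[GBG]u,w\ra$. This form is bounded, and it vanishes if the supports are more than $4Kh$ apart. By \eqref{eq:SK}, Lemma~\ref{lem:flat}\,a) and \eqref{eq:mass}, it suffices to show that
\begin{equation}\label{eq:inout}
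\mathfrak s(u,w)\to0\quad\text{for}\quad u=(\lambda\gamma)^{1/2}Gf_y,\quad w=(\lambda\gamma)^{1/2}G^*f'_y,
\end{equation}
with $y,f,f'$ as in Lemma~\ref{lem:source}. Here $u$ is outgoing and $w$ is incoming. We prove next that $\mathfrak s$ does not couple different directions.

5) Let $d_0,\delta>0$, and let $\theta,\theta'\in S^2$ satisfy $|\theta-\theta'|\ge d_0$. We claim that eventually
\begin{equation}\label{eq:dir}
|\mathfrak s(u,w)|\le\delta\big(\|u\|^2+\|w\|^2\big)+C_\delta\big(\|(h\nabla-i\theta)u\|^2+\|(h\nabla-i\theta')w\|^2\big)
\end{equation}
for all $u,w\in H^1$ supported within distance $O(1/\gamma)$ of $y$ and at distance at least $2\lambda^{-7/8}$ from $\partial\Omega$.

Take $0\le\psi\in C_c^\infty(\{|x|<1\})$ with integral one and a large $R$. In \eqref{eq:SK} we write the center of the bump as $z+hY$, average over $Y$ with the weight $R^{-3}\psi(Y/R)$, and integrate over $h^{-3}\dd z$. On $B(z,2Rh)$, Poincar\'e's inequality allows us to replace $u$ by a plane wave $h^{-3/2}e^{i\theta\cdot(x-z)/h}\alpha(z)$. The error is $O(R)$ times the local norm of $(h\nabla-i\theta)u$, and $\int|\alpha|^2h^{-3}\dd z\lesssim\|u\|^2$. We treat $w$ in the same way. The errors are covered by the right side of \eqref{eq:dir}.

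It remains to show that
\begin{equation}\label{eq:avg}
\int R^{-3}\psi(Y/R)e^{ik\cdot Y}\lambda\gamma\big\la BG(F(\cdot-Y))_z,G^*(F'(\cdot-Y))_z\big\ra\dd Y
\end{equation}
is eventually small if $R$ is large. Here $k=\theta-\theta'$, and $F,F'$ range over a bounded subset of $C_c^\infty$. By \eqref{eq:mass}, every limit of the forms $\lambda\gamma\la BGf_z,G^*f'_z\ra$ equals $\la B_\infty\cF f,\cF f'\ra$ for a contraction $B_\infty$. So the limit superior of the modulus of \eqref{eq:avg} is at most a constant times the trace norm of the operator on $L^2(S^2)$ with kernel
\[\hat\psi\big(R(\vartheta-\vartheta'-k)\big)\,\cF F(\vartheta)\otimes\ol{\cF F'(\vartheta')}.\]
We split $\cF F$ smoothly into a part supported in the band $\{|2\vartheta\cdot k-|k|^2|\le2\beta\}$ and a part vanishing on the band of half that width. The first part gives an average of rank one operators of norm $O((\beta/d_0)^{1/2})$. For the second part we have $|\vartheta-\vartheta'-k|\gtrsim\beta$. Its kernel thus tends to zero in $C^\infty$, and hence in trace norm, as $R\to\infty$. Choosing first $\beta$ and then $R$ proves \eqref{eq:dir}.

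6) We now show \eqref{eq:inout}, using Lemma~\ref{lem:source}\,b) with $r=1/\gamma$. Let $y_\infty'$ be the mirror image of $y_\infty$, or $y_\infty'=y_\infty$ if the boundary disappears in the limit. Over a point $x$, the measure of $u$ is carried by the directions of $x-y_\infty$ and $x-y'_\infty$. The measure of $w$ is carried by the opposite directions.

At the cost of an arbitrarily small error, we cut both functions off to a compact set that avoids the boundary and the segment $[y_\infty,y'_\infty]$. On this set the directions are Lipschitz functions of $x$, and those of $u$ and $w$ are separated by some $2d_0>0$.

We decompose $u$ and $w$ by a microlocal partition of unity of mesh $\beta$ in position and direction. Pieces whose symbol vanishes near the support of the respective measure tend to zero. Each remaining piece interacts with a number of others that is bounded independently of $\beta$. Summing \eqref{eq:dir} over these pairs, we obtain $\limsup|\mathfrak s(u,w)|\lesssim\delta+C_\delta\beta^2$. We let $\beta\to0$ and then $\delta\to0$.
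\end{proof}

\section{Observability estimate}\label{sec:4}

The core of our argument is the following estimate at high frequencies.

\begin{Proposition}\label{prop:high}
There is $\gamma_0$, depending only on the data in \textup{(H)} and on $\varphi,c_0$, with the following property. Let $\gamma\ge\gamma_0$ and let $O\Subset\Omega$ be a ball. Then almost surely, for every sufficiently large $\tau$ there is $\lambda=\tau+O(1)$ such that
\[\|u\|\lesssim\|(D+V_{q_0+q_\lambda}-\tau)u\|+\|u\|_{L^2(O)},\qquad u\in\dom D,\]
with a constant independent of $\tau$.
\end{Proposition}

We prepare the proof by three lemmas. Put $a=\1_O$. For an operator $\Sigma=\Pi\Sigma\Pi$ we set
\[G_\Sigma=(P+V_{q_0}-ia-i\gamma-\Sigma)^{-1}.\]
We first solve the Dyson equation on $\ran\Pi$.

\begin{Lemma}\label{lem:dyson}
There is $\gamma_0$, independent of $O$, such that for $\gamma\ge\gamma_0$ and $\lambda\ge\gamma^{10}$ one can find $\Sigma$ with $\|\Sigma\|\le\gamma/4$ and
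\begin{equation}\label{eq:dyson}
\Sigma=\gamma\Pi(\cS[G_\Sigma]-\zeta)\Pi.
\end{equation}
Moreover, for $\lambda^{-1/10}\le r\le1/\gamma$ the inequalities of Proposition~\ref{prop:scat}\,b) hold for $G_\Sigma$ with the constant $c_1/4$.
\end{Lemma}

\begin{proof}
Let $C_0=1+\|V_{q_0}\|$, $0<\delta\le\frac14$ and $\gamma\ge C_0/\delta$. Consider the compact convex set
\[\mathcal K=\{\Sigma=\Pi\Sigma\Pi\mid\|\Sigma\|\le\delta\gamma,\ \|\Psi(\Sigma)\|\le\delta\gamma/2\}.\]
For $\Sigma\in\mathcal K$ and $\Sigma'=\Sigma+ia-V_{q_0}$ we have $\|G_\Sigma\|\le2/\gamma$ and
\begin{equation}\label{eq:GS}
G_\Sigma=G+GBG,\qquad B=\Sigma'+\Sigma'G_\Sigma\Sigma'.
\end{equation}
Here $\|B\|\le4\delta\gamma$ and $\|B-\Sigma\|\le C_0+8\delta^2\gamma$.

Let $\Phi(\Sigma)$ be the right side of \eqref{eq:dyson}. By Proposition~\ref{prop:scat}\,a), $\Phi(\Sigma)=\Psi(B)+o(\gamma)$ as $\gamma\to\infty$, uniformly for $\lambda\ge\gamma^{10}$. Part c) then yields
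\[\|\Phi(\Sigma)\|\le\tfrac12\delta\gamma+C_1(C_0+8\delta^2\gamma)+o(\gamma),\qquad\|\Psi(\Phi(\Sigma))\|=o(\gamma).\]
For small $\delta$ and large $\gamma$, the continuous map $\Phi$ thus preserves $\mathcal K$. Brouwer's theorem gives \eqref{eq:dyson}.

Lemma~\ref{lem:mor}\,b) implies $\|\1_{B(x_0,r)}GBG\1_{B(y,4h)}\|^2\lesssim\delta^2rh$, and likewise for $(GBG)^*$. By \eqref{eq:SK} and \eqref{eq:GS}, the lower bounds therefore persist with the constant $c_1/2-C\delta^2$. We fix $\delta$ small enough and then choose $\gamma_0$.
\end{proof}

From now on $\gamma\ge\gamma_0$ and $O$ are fixed, and constants may depend on them. The symbol $o(1)$ refers to $\lambda\to\infty$ and to the operator norm. We define the positivity preserving map
\[\cT[B]=\gamma\Pi\cS[G_\Sigma^*BG_\Sigma]\Pi.\]
It is uniformly bounded by \eqref{eq:GS} and Lemma~\ref{lem:tails}. The operator $\cT^j[a]$ describes the energy that is absorbed after $j$ scattering events.

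\begin{Lemma}\label{lem:spread}
There are $J\in\mathbb N$ and $c>0$ such that $\sum_{j=1}^J\cT^j[a]\ge c\Pi$ for all large $\lambda$.
\end{Lemma}

\begin{proof}
Fix $r\le1/\gamma$, points $x_0,x_1$ at distance at most $2r$, and a smooth function $0\le\psi\le1$ supported in $B(x_1,r/2)$. Let $u\in\ran\Pi$ be a unit vector. Then either $\|\psi u\|\le\lambda^{-1/8}$ or $\|P\psi u\|\le\lambda^{1/2}\|\psi u\|$. In the second case Lemma~\ref{lem:dyson} applies to $\psi u$. In \eqref{eq:SK} we may replace $\psi u$ by $\psi(y)u$, with an error $o(1)$. Since $\cS[B]\ge\cS_2[B]$ for $B\ge0$, we obtain
\begin{equation}\label{eq:step}
\cT[\1_{B(x_0,r)}]\ge c\,\Pi\psi^2\Pi-o(1).
\end{equation}

Let $\mathcal G$ be the set of $x\in\ol\Omega$ for which there are $J$, $c>0$ and a real smooth $\psi$ with $\psi(x)\ne0$ such that $\sum_{j=1}^J\cT^j[a]\ge c\Pi\psi^2\Pi-o(1)$. This set is relatively open. It is non-empty, by \eqref{eq:step} for a ball in $O$.

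Suppose that $\mathcal G\ne\ol\Omega$. By connectedness there is $x_0\in\mathcal G$ whose distance $2r$ to $\ol\Omega\setminus\mathcal G$ is at most $1/\gamma$. Let $x_1\notin\mathcal G$ be a nearest point. The closure of $B(x_0,r)$ is a compact subset of $\mathcal G$, so that
\[\sum_{j=1}^J\cT^j[a]\ge c\,\Pi\1_{B(x_0,r)}\Pi-o(1)\]
for some $J$ and $c>0$. We apply $\cT$ to this inequality. From $G_\Sigma^*(1-\Pi)G_\Sigma\lesssim\lambda^{-1/4}\la P\ra^{-1}$, \eqref{eq:Slog} and the Cauchy--Schwarz inequality we deduce
\begin{equation}\label{eq:TPi}
\cT[B]=\cT[\Pi B\Pi]+o(1)\|B\|.
\end{equation}
Hence \eqref{eq:step} shows that $x_1\in\mathcal G$, a contradiction. So $\mathcal G=\ol\Omega$, and the assertion follows by compactness.
\end{proof}

We turn to the free model. Expanding the white noise in an orthonormal basis, we write $V_{q_\lambda}=\sum g_jV_j$. Let $L=\sum V_j\otimes\ell_j$, and identify operators $B$ on $\cH$ with $B\otimes1$. Then
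\begin{equation}\label{eq:L}
L^*BL=\gamma\cS[B].
\end{equation}
We further introduce
\[K_0=P+\gamma\Re\zeta+V_{q_0}-ia,\qquad\Lambda=\log^3\lambda,\qquad\Theta=(1+|P|/\Lambda)^{1/2}.\]

\begin{Lemma}\label{lem:free}
For large $\lambda$, the operator $\Theta^{-1}(K_0+L+L^*)\Theta^{-1}$ has an inverse that is bounded uniformly in $\lambda$.
\end{Lemma}

\begin{proof}
1) Let $Z=G_\Sigma L$ and $Z_0=\Pi Z\Pi$. By \eqref{eq:L}, we have $(Z_0^n)^*Z_0^n=\cT^n[\Pi]$. The operator $\Gamma=\gamma\Pi+\Im\Sigma$ lies between $\frac34\gamma\Pi$ and $\frac54\gamma\Pi$. We take imaginary parts in \eqref{eq:dyson} and use
\[\Im G_\Sigma=G_\Sigma^*(\gamma+\Im\Sigma+a)G_\Sigma.\]
Together with \eqref{eq:TPi}, this gives the energy balance $\Gamma=\cT[\Gamma]+\cT[a]+o(1)$. Iterating it and applying Lemma~\ref{lem:spread}, we obtain $\cT^J[\Gamma]\le(1-c')\Gamma$ for some $c'>0$. Hence $\|Z_0^n\|\le\frac14$ for a fixed $n$ and all large $\lambda$.

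2) By \eqref{eq:GS}, the operator $\la P\ra^{1/2}G_\Sigma\la P\ra^{1/2}$ is uniformly bounded, and so is $\Theta G_\Sigma\Theta$. With \eqref{eq:Slog} we infer $\|\la P\ra^{1/2}Z\|\lesssim\log\lambda$. Consequently the operators
\[(\Theta-1)Z,\qquad(1-\Pi)Z,\qquad Z(1-\Pi)\Theta^{-1}\]
are $o(1)$. Thus $Y:=\Theta Z\Theta^{-1}=Z_0\Theta^{-1}+o(1)$ and $\Theta^{-1}Z_0=Z_0+o(1)$. It follows that $Y$ is uniformly bounded and that $Y^n=Z_0^n\Theta^{-1}+o(1)$ has norm at most $\frac12$. So $(1+Y)^{-1}$ is uniformly bounded.

The same is true for $\tilde Y=\Theta G_\Sigma^*L\Theta^{-1}$. Indeed, Lemma~\ref{lem:spread} and step 1) remain valid with $G_\Sigma$ and $G_\Sigma^*$ exchanged.

3) Equation \eqref{eq:L} and $\Im\zeta=1$ lead to the factorization
\[(1+L^*G_\Sigma)G_\Sigma^{-1}(1+G_\Sigma L)=K_0+L+L^*+R,\qquad R=\gamma(\cS[G_\Sigma]-\zeta)-\Sigma.\]
We have $\Pi R\Pi=0$ by \eqref{eq:dyson}, and $\|R\|\lesssim\log\lambda$ by \eqref{eq:Slog} and \eqref{eq:GS}. Hence $\Theta^{-1}R\Theta^{-1}=o(1)$. Multiplied by $\Theta^{-1}$ on both sides, the left side has the uniformly bounded inverse $(1+Y)^{-1}\Theta G_\Sigma\Theta(1+\tilde Y^*)^{-1}$.
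\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
1) Let $W=\lambda^{1/20}$ and $\rho_1=Wh$. We split $X=\Theta^{-1}V_{q_\lambda}\Theta^{-1}$ into three parts. The part $X_3$ contains the scales $\rho>\rho_1$, and
\[X_2=(1-\Pi_W)(X-X_3)(1-\Pi_W),\qquad X_1=X-X_2-X_3.\]
In this proof $\lessapprox$ means an inequality up to a power of $\log\lambda$. Since $\Theta^{-2}\le\Lambda\la P\ra^{-1}$, estimate \eqref{eq:Slog} gives $s(X)\lessapprox1$ and $s(X_2)^2\lessapprox1/W$.

Let $\cS'$ be the part of $\cS$ with $\rho>\rho_1$. Then $s(X_3)^2=\gamma\|\Theta^{-1}\cS'[\Theta^{-2}]\Theta^{-1}\|$ and $\|\cS'[1]\|\lesssim1/\rho_1$. On $\ran\Pi_{\lambda/2}$ we use \eqref{eq:dyadic} and Lemma~\ref{lem:tails}. On its complement we use $\Theta^{-2}\lesssim\Lambda h$. This yields $s(X_3)^2\lessapprox1/W$, and thus also $s(X_1)\lessapprox1$.

2) To estimate $v(X_1)$, take $b$ in the unit ball of $L^2(m)$ and put
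\[p=\int_{\rho_\lambda<\rho\le\rho_1}\rho^{1/2}\varphi_{\rho,y}\,b(\rho,y)\dd m.\]
Schur's test in $y$ and the Cauchy--Schwarz inequality in $\rho$ give $\|p\|_{L^2}\lesssim\rho_1^2$ and $\|\nabla p\|_{L^2}\lesssim\rho_1$. The value of $X_1$ corresponding to $b$ has Hilbert--Schmidt norm $\lesssim\|\Pi_WV_p\Theta^{-1}\|_{\HS}$. Lemmas~\ref{lem:flat}\,b) and \ref{lem:mor}\,c) imply
\begin{align*}
\|\Pi_WV_p\Theta^{-1}\|_{\HS}^2&\lessapprox\|\Pi V_p\Pi\|_{\HS}^2+\lambda^{-1/4}\|\Pi_WV_p\|_{\HS}^2\\
&\lesssim\lambda^{-1/4}W^3=\lambda^{-1/10}.
\end{align*}
Hence $v(X_1)\lessapprox\lambda^{-1/20}$.

3) We compress to the range of $\1_{[0,\lambda^{10}]}(|D|)$, which has dimension $N\lesssim\lambda^{30}$. This does not increase $s$ or $v$. By \eqref{eq:trunc} and $\|L\|\lesssim\lambda^{3/2}$, both $\Theta^{-1}(K_0+V_{q_\lambda})\Theta^{-1}$ and its free model are block diagonal for this decomposition, up to $o(1)$. Their high frequency blocks equal $P\Theta^{-2}+o(1)$, and so have inverses of norm $o(1)$. It therefore suffices to invert the compressions.

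By Lemma~\ref{lem:free} and step 1), the compression of $\Theta^{-1}K_0\Theta^{-1}+X_{1,\rm free}$ has a uniformly bounded inverse. We apply Theorem~\ref{thm:BBH} with $t=\lambda^{1/100}$ to the self-adjoint dilations $\big(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\big)$ of these matrices. We then add $X_2$ and $X_3$, which are small by \eqref{eq:tropp}. It follows that, with probability at least $1-\lambda^{-2}$, the compression of $\Theta^{-1}K_0\Theta^{-1}+X$ has an inverse bounded by a deterministic constant.

4) We use the Borel--Cantelli lemma along an arithmetic progression of frequencies $\lambda$. Since $\Theta\ge1$, almost surely $\|u\|\le C\|(K_0+V_{q_\lambda})u\|$ for all large $\lambda$ in the progression. The constant $C$ does not depend on the step size, which we take smaller than $1/2C$. Given $\tau$, we choose the element $\lambda$ closest to $\tau+\gamma\Re\zeta$. The assertion follows.
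\end{proof}

Unique continuation is not available for coefficients as rough as ours. We treat bounded frequencies by analytic perturbation instead.

\begin{Lemma}\label{lem:ucp}
Let $O\Subset\Omega$ be a ball. Almost surely, $A_0$ has no eigenfunction with non-zero eigenvalue whose electric part vanishes on $O$.
\end{Lemma}

\begin{proof}
1) Let $\mathcal B(M)$ be the set of $p\in C(\ol\Omega,\R)$ for which the medium \eqref{eq:medium} with $q=p$ has such an eigenfunction with eigenvalue $i\tau$, $0<|\tau|\le M$. On the $L^2$-orthogonal complement of $\mathcal N$ in $H_{t0}(\curl)$ we consider the forms
\[\int\mu^{-1}\curl E\cdot\curl\ol E\dd x\qquad\text{and}\qquad\min_{F\in\mathcal N}\int\epsilon(E+F)\cdot\ol{(E+F)}\dd x.\]
The first one is coercive and the second one is compact. The numbers $\tau^{-2}$ are the eigenvalues of the second form relative to the first, and the electric field is the minimizer $E+F$. The forms and the minimizer depend analytically on $p$. In particular, $\mathcal B(M)$ is closed. It does not contain $0$, by \eqref{eq:forms} and unique continuation for differential forms \cite{AKS}.

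2) Suppose that $p'+tp\in\mathcal B(M)$ for infinitely many $t\in[0,1]$. We claim that $p'\in\mathcal B(Me^{2\|p\|_\infty})$.

Near any $t$, the frequencies in a bounded interval form finitely many distinct analytic branches with analytic eigenprojections \cite[Chapter~VII]{Ka}. Differentiating the forms gives $|\partial_t\log\tau|\le2\|p\|_\infty$. For each branch, the Gram determinant in $L^2(O)$ of the electric parts of an analytic basis of eigenfunctions is analytic. We call the branch bad if this determinant vanishes identically.

Let $I$ be the set of $t\in[0,1]$ near which there is a bad branch with $\tau(t)\le Me^{2(1-t)\|p\|_\infty}$. It contains every accumulation point of the given parameters, and for the same reason it is closed. By the bound on the derivative, each $t>0$ in $I$ has a left neighborhood in $I$. Thus $0\in I$, as claimed.

3) Expanding the white noise, we can write $q=\sum g_jp_j$ with continuous $p_j$, and the series converges uniformly almost surely. Let $s_n$ be its partial sums. Given $M$ and $R$, choose $\delta>0$ such that $\mathcal B(Me^{2R})$ contains no function of norm at most $\delta$. Consider the event
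\[\{q\in\mathcal B(M),\ \|s_n\|_\infty\le R,\ \|q-s_n\|_\infty\le\delta\}.\]
We condition on $q-s_n$ and on the direction of $(g_1,\dots,g_n)$. By step 2), only finitely many lengths of this vector lead to the event, so that it has probability zero. The union over $n,R,M\in\mathbb N$ gives the assertion.
\end{proof}

We can now state our first main result.

\begin{Theorem}\label{thm:obs}
Let \textup{(H)} hold, let $\gamma\ge\gamma_0$, and let $\epsilon,\mu$ be given by \eqref{eq:medium} and \eqref{def:q}. Almost surely, for every non-empty open set $\omega\subseteq\Omega$ there are $T_0,C>0$ such that
\[\int_\Omega\big(|E_0|^2+|H_0|^2\big)\dd x\le C\int_0^{T_0}\!\!\int_\omega|E|^2\dd x\dd t\]
for all solutions of \eqref{eq:maxwell} with $\sigma=0$ and initial value $(E_0,H_0)\in X_0$.
\end{Theorem}

\begin{proof}
We fix a realization for which \eqref{eq:trunc}, Proposition~\ref{prop:high} and Lemma~\ref{lem:ucp} hold for all balls of a countable base. Choose such a ball $O\Subset\omega$. Since $A_0$ is skew-adjoint, by \cite[Theorem~6.6.1]{TW} exact observability is equivalent to the resolvent estimate
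\begin{equation}\label{eq:hautus}
\|w\|\lesssim\|(iA_0-\tau)w\|+\|E\|_{L^2(\omega)}
\end{equation}
for all $\tau\in\R$ and $w=(E,H)\in X_0\cap\dom A_0$.

Let $\tau$ be large, $f=(iA_0-\tau)w$, and let $\lambda$ be as in Proposition~\ref{prop:high}. Let $A_\lambda$ be the undamped operator with $q_\lambda$ in place of $q$. By \eqref{eq:trunc},
\[\|(iA_\lambda-\tau)w\|\lesssim\|f\|+\lambda^{-1/5}\|w\|.\]
The component of $w$ in $\ker A_\lambda$ is bounded by $\tau^{-1}$ times this quantity. To the orthogonal component we apply Proposition~\ref{prop:high} by means of \eqref{eq:forms}. This gives $\|w\|\lesssim\|f\|+\|w\|_{L^2(O)}$.

Take a real $\chi\in C_c^\infty(\omega)$ with $\chi=1$ on $O$. We insert the equations into the identity $\int\curl H\cdot\chi^2\ol E=\int H\cdot\curl(\chi^2\ol E)$ and obtain
\[\|\chi H\|^2\lesssim\|\chi E\|^2+\tau^{-1}\|w\|\big(\|w\|+\|f\|\big).\]
So \eqref{eq:hautus} holds for large $\tau$, and by complex conjugation for large $-\tau$. For bounded $\tau$ it follows from Lemma~\ref{lem:ucp} and the compactness of the resolvent on $X_0$.
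\end{proof}

\section{Exponential decay}

Our second main result concerns the damped system. Let $P_\sigma$ be the orthogonal projection in $X_e$ onto the space $\ker A$ of equilibria.

\begin{Theorem}\label{thm:decay}
Let \textup{(H)} hold, let $\gamma\ge\gamma_0$, and let $\epsilon,\mu$ be given by \eqref{eq:medium} and \eqref{def:q}. Almost surely, for every conductor $\sigma$ there are $M,\beta>0$ such that
\[\|(T(t)-P_\sigma)(E_0,H_0)\|_{L^2}\le Me^{-\beta t}\|(E_0,H_0)\|_{L^2}\]
for all $t\ge0$ and $(E_0,H_0)\in X_e$.
\end{Theorem}

The charges created by the conductor only affect the frequency zero. They are controlled by the next lemma, whose closed range argument is that of \cite{Wa}.

\begin{Lemma}\label{lem:zero}
For a conductor $\sigma$ we have $\|w-P_\sigma w\|\lesssim\|Aw\|$ for all $w\in\dom A$.
\end{Lemma}

\begin{proof}
Let $w=(E,H)$. The dissipation identity
\begin{equation}\label{eq:diss}
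\Re\la Aw,w\ra=-\int_\omega\sigma E\cdot\ol E\dd x
\end{equation}
shows that $\ker A$ consists of the fields with $E\in\mathcal N$, $E|_\omega=0$ and $\curl H=0$.

By \eqref{eq:conductor}, the restrictions of $H^1_0(\Omega)$ to $\omega$ are the functions in $H^1(\omega)$ that vanish on $\partial\omega\cap\partial\Omega$. They form a closed subspace. The gradient on $H^1(\omega)$ has closed range and finite-dimensional kernel, so it maps this subspace onto a closed subspace of $L^2(\omega)$. Since $\nabla H^1_0(\Omega)$ has finite codimension in $\mathcal N$, the restriction map $\mathcal N\to L^2(\omega)$ has closed range as well.

Combining this fact with the closed range of the two curl operators and \eqref{eq:diss}, we obtain
\[\|w-P_\sigma w\|\lesssim\|\curl E\|+\|\curl H\|+\|E\|_{L^2(\omega)}\lesssim\|Aw\|+\|Aw\|^{1/2}\|w\|^{1/2}.\]
We apply this inequality to $w-P_\sigma w$.
\end{proof}

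\begin{proof}[Proof of Theorem~\ref{thm:decay}]
We take a realization as in the proof of Theorem~\ref{thm:obs}. Since $T(\cdot)$ is contractive, $\ker A=\ker A^*$. Hence $X=(\ker A)^\perp$ is invariant, and $T(t)-P_\sigma=T(t)(1-P_\sigma)$.

Let $w=(E,H)\in X\cap\dom A$, $\tau\in\R$ and $f=(i\tau-A)w$. By Lemma~\ref{lem:zero} there is $\tau_1>0$ such that $\|w\|\lesssim\|f\|$ for $|\tau|\le\tau_1$.

For $|\tau|\ge\tau_1$, estimate \eqref{eq:hautus} extends to all of $\dom A_0$, because the component of $w$ in $\ker A_0$ is bounded by $\tau_1^{-1}\|(i\tau-A_0)w\|$. Using \eqref{eq:diss}, we conclude
\[\|w\|\lesssim\|f\|+\|E\|_{L^2(\omega)}\lesssim\|f\|+\|f\|^{1/2}\|w\|^{1/2}.\]
Thus $\|w\|\lesssim\|(i\tau-A)w\|$ on $X$, uniformly in $\tau\in\R$.

Boundary points of the spectrum are approximate eigenvalues. So $i\R$ belongs to the resolvent set of $A|_X$, and the resolvent is bounded there. By the Gearhart--Pr\"uss theorem \cite{Pr}, a contraction semigroup on a Hilbert space with this property is exponentially stable.
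\end{proof}

The strength $\gamma$ has to be large, but this does not force $q$ to be large.

\begin{Corollary}\label{cor:dense}
Let \textup{(H)} hold, $0<\alpha<\frac12$ and $\delta>0$. There is a real function $q$ with $\|q\|_{C^\alpha(\ol\Omega)}<\delta$ such that the medium $(e^{-2q}\epsilon_0,e^{2q}\mu_0)$ is exactly observable from every non-empty open set and is exponentially stabilized by every conductor, in the sense of Theorems~\ref{thm:obs} and~\ref{thm:decay}.
\end{Corollary}

\begin{proof}
For $\gamma=\gamma_0$, the law of $q$ is a centered Gaussian measure on the closure of $C^\infty(\ol\Omega)$ in $C^\alpha(\ol\Omega)$, which is a separable Banach space. It therefore gives positive mass to every ball around $0$. Almost every element of such a ball satisfies both theorems.
\end{proof}

\end{document}
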